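\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}{\noindent{\em Proof:}}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Var}{\mathrm{Var}}

\begin{document}
\title{Non-equilibrium fluctuations beyond shocks for asymmetric zero-range processes in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the density fluctuations of attractive zero-range processes with a drift, in Euler scaling and out of equilibrium. In every dimension $d$ and at all times, the empirical density is concentrated around its mean at the optimal scale $N^{-d/2}$. For concave or convex jump rates we prove the central limit theorem, both before and after shocks form: the dynamics adds no noise, and the initial fluctuations are carried along the generalized characteristics. To our knowledge, such a theorem was previously available only for a few special one-dimensional models.
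\end{abstract}

\section{Introduction}

The subject of this paper is the central limit theorem for particle systems whose density obeys a nonlinear hyperbolic conservation law.

Let $\T_N^d=(\Z/N\Z)^d$ and $\T^d=(\R/\Z)^d$, with $d\geq1$. We consider the zero-range process $\eta_t\in\{0,1,2,\dots\}^{\T_N^d}$ with generator
\begin{equation}\label{gen}
L_Nf(\eta)=N\sum_{x\in\T_N^d}\sum_{e\in\Z^d}p(e)\,g(\eta(x))\big[f(\eta-\delta_x+\delta_{x+e})-f(\eta)\big].
\end{equation}
Here $\eta(x)$ is the number of particles at $x$, the rate $g$ is nondecreasing, and the jump law $p$ has finite range and mean $m\neq0$. At time zero the occupation numbers are independent, with means $\rho_0(x/N)$. The hypotheses are listed in Section 2.

This system has two time-scales. Occupation numbers change in a time of order $1/N$, while the density changes in a time of order one. Averaging the fast current $g(\eta(x))$ with respect to the equilibrium of density $\rho$ gives a function $\Phi(\rho)$, and leads to
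\begin{equation}\label{cl}
\partial_t\rho+m\cdot\nabla\Phi(\rho)=0,\qquad\rho(0,\cdot)=\rho_0.
\end{equation}
Convergence of the empirical density to the entropy solution of \eqref{cl} is a theorem of Rezakhanlou \cite{R91}. The solution usually develops shocks in finite time.

Describing the fluctuations in such a limit, away from equilibrium, is a long-standing problem; see Spohn \cite{Sp} and Kipnis and Landim \cite[Chapter 11]{KL}. In diffusive scaling there are the one-dimensional results of Ferrari, Presutti and Vares \cite{FPV} and of Chang and Yau \cite{CY}. Jara and Menezes \cite{JM} and, recently, Landim and Sethuraman \cite{LS} treated exclusion processes in dimension $d\leq3$. These arguments use the diffusive acceleration of time and a smooth limit profile. As Marahrens, Menegaki and Mouhot \cite{MMM} point out, the quantitative methods developed for hydrodynamic limits do not cover shocks.

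Less is known in Euler scaling. Ferrari and Fontes \cite{FF} showed that the fluctuations of a shock in the nearest-neighbour exclusion process on $\Z$ are determined by the initial configuration. General profiles were handled by Rezakhanlou \cite{R02} for totally asymmetric exclusion, and by Sepp\"al\"ainen \cite{Se} for Hammersley's process. Both proofs rest on an exact microscopic Hopf--Lax formula, which is particular to such one-dimensional models. For wider classes of one-dimensional nearest-neighbour systems, Bal\'azs \cite{Ba} and Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{BKS} studied the current in the stationary state. This leaves the question of whether the picture of \cite{FF,R02,Se} persists when no exact formula is available, and in particular when $d\geq2$.

We show that it does. Let $Y_t^N$ be the empirical density, centered at its mean and multiplied by $N^{d/2}$. For every nondecreasing Lipschitz rate, $Y_t^N$ satisfies a sub-Gaussian bound at all times (Theorem \ref{conc}). If the rate is also concave or convex, then for all $t\geq0$ and all Lipschitz $G$,
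\[
\E\big|Y_t^N(G)-Y_0^N(G\circ\mathcal X_t)\big|^2\longrightarrow0,
\]
where $\mathcal X_t$ is the forward characteristic map of \eqref{cl}. A functional central limit theorem follows (Theorem \ref{main}). The dimension and the range of the jumps are arbitrary, and the initial profile may be discontinuous. We know of no earlier result of this kind for a nonlinear flux in dimension $d\geq2$, even before the first shock.

Our argument loosely resembles the method by which Fu, Wan, Liu and Liu \cite{FWLL}, building on Liu \cite{Li} and Br\'ehier \cite{Br}, reached the order $1/2$ in averaging for hyperbolic-parabolic equations. They telescope conditional expectations in time, so that each term is the response of an expectation to a small change of the slow variable. They then bound this response through the linearized dynamics. In our setting the small change is the jump of one particle, and the linearized dynamics is the motion of a second class particle. The bound in \cite{FWLL} comes from strong dissipativity, which a conservative system lacks. Ours comes from the following observation. A second class particle is a time change of a random walk, and once the path of that walk is frozen, the particles started along it form a one-dimensional order-preserving flow. This holds in any dimension and is unaffected by shocks.

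Some other ingredients are borrowed. That a second class particle follows the characteristics was proved in one dimension by Rezakhanlou \cite{R95}. Comparing second class particles through concavity of the rate is the idea behind the microscopic concavity of \cite{BKS}. The measure \eqref{hat} is taken from Bal\'azs and Sepp\"al\"ainen \cite{BS}, and the differentiation formula \eqref{deriv} is due, on the line, to Bouchut and James \cite{BJ2}.

Section 2 fixes the assumptions and collects known facts. Section 3 constructs the order-preserving flow and derives an energy inequality from it. Section 4 proves an averaging principle for the second class particle. The concentration bound and tightness are obtained in Section 5, and the central limit theorem in Section 6. The last section supplies the form of the hydrodynamic limit used in Section 4.

\section{Preliminary}

Functions on $\T^d$ and $\T_N^d$ are identified with periodic functions. For bounded measurable $G$ on $\T^d$, let $G^N(x)$ be its average over the cube $N^{-1}(x+[0,1)^d)$, and set
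\[
\langle\eta,G\rangle=\sum_x\eta(x)G^N(x),\qquad
Y_t^N(G)=N^{-d/2}\big(\langle\eta_t,G\rangle-\E\langle\eta_t,G\rangle\big).
\]
We write $|G|_{BV}$ for the total mass of $|\nabla G|$, so that $|G|_{BV}\leq\Lip(G)$. The semigroup of \eqref{gen} is $P_t$. It conserves $|\eta|=\sum_x\eta(x)$. We put $D_xf(\eta)=f(\eta+\delta_x)-f(\eta)$, and denote by $Df(\eta)$ the function $x\mapsto D_xf(\eta)$.

The equilibrium marginal of density $\rho>0$ is the probability measure
\[
\nu_\rho(k)\ \propto\ \frac{\Phi(\rho)^k}{g(k)!},\qquad g(k)!=g(1)\cdots g(k),\quad k\geq0,
\]
where $\Phi(\rho)$ is chosen so that the mean is $\rho$. Its variance is denoted by $\chi(\rho)$. We work under the following assumptions.

\medskip
(A1) The probability $p$ is supported in $\{e\in\Z^d:0<|e|\leq R\}$, its support generates the group $\Z^d$, and $m=\sum_eep(e)\neq0$. We take $N>2R$.

(A2) We have $g(0)=0<g(1)$, and $a(k):=g(k+1)-g(k)$ satisfies $0\leq a(k)\leq\bar a<\infty$.

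(A3) The Borel function $\rho_0$ is continuous at almost every point, bounded, and bounded away from zero. The law of $\eta_0$ is $\bigotimes_x\nu_{\rho_0(x/N)}$.

(A4) The sequence $a(k)$ is monotone and not constant.

\begin{remark}
Assumption (A4) says that $g$ is concave or convex, and leaves out independent particles. Examples are $\mathbf 1_{\{k\geq1\}}$, $\min(k,n)$, $1-q^k$ and $k^q$ with $0<q<1$, and $k^2/(k+1)$. It is not used in Sections 3, 5 and 7.
\end{remark}

\begin{remark}
We fix a compact interval $I\subset(0,\infty)$ whose interior contains $[\inf\rho_0,\sup\rho_0]$. All profiles below take values in $I$. Positive constants $c,C$ may change between occurrences, but never depend on $N$.
\end{remark}

Under (A2), $\Phi$ is a smooth increasing bijection from $(0,\infty)$ onto $(0,\sup g)$, with $\Phi(\rho)=\nu_\rho(g)$ and $\Phi'=\Phi/\chi$. The product measures with constant density are stationary \cite[Chapter 2]{KL}. Define
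\begin{equation}\label{hat}
\hat\nu_\rho(k)=\partial_\rho\sum_{j>k}\nu_\rho(j)=\frac1{\chi(\rho)}\sum_{j>k}(j-\rho)\nu_\rho(j).
\end{equation}
These numbers are positive, are continuous in $\rho$, and sum to one. In particular $\nu_\rho$ increases stochastically with $\rho$. For $f$ with bounded increments, summation by parts gives
\begin{equation}\label{russo}
\partial_\rho\nu_\rho(f)=\sum_k\hat\nu_\rho(k)\big(f(k+1)-f(k)\big).
\end{equation}

\begin{proposition}\label{static}
Let $\mu$ be a product over $\T_N^d$ of measures $\nu_\rho$ with densities in $I$. Suppose that $|D_xf|\leq\beta$ for all $x$. Then
\begin{align}
\Var_\mu(f)&\leq C\sum_x\mu\big(|D_xf|^2\big),\label{poinc}\\
\mu\big(\exp(f-\mu(f))\big)&\leq\exp(C\beta^2N^d)\quad\text{if }\beta\leq c.\label{azuma}
\end{align}
Under (A4), $\Phi''$ vanishes nowhere on $(0,\infty)$.
\end{proposition}
\begin{proof}
Since $\max_I\Phi<\sup g$, there is $\vartheta<1$ with $\nu_\rho(k)\leq C\vartheta^{k-j}\nu_\rho(j)$ for $k\geq j$ and $\rho\in I$. For a function of one site, therefore,
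\[
\nu_\rho(k)^{1/2}|f(k)-f(0)|\leq C\sum_{j<k}\vartheta^{(k-j)/2}\nu_\rho(j)^{1/2}|f(j+1)-f(j)|.
\]
Young's convolution inequality and tensorization of the variance give \eqref{poinc}. For \eqref{azuma}, reveal the sites one by one. The martingale increment at $x$ is bounded by $\beta(\eta(x)+C)$. It remains to use $\exp y\leq1+y+y^2\exp|y|$ and the geometric tail of $\nu_\rho$.

Finally, $Q=\partial_\rho^2\nu_\rho/\nu_\rho$ is a quadratic polynomial in $k$, orthogonal in $L^2(\nu_\rho)$ to affine functions. It thus has two distinct roots in $(0,\infty)$. Extend $g$ by linear interpolation, and let $l$ be the affine function equal to $g$ at these roots. By (A4), $(g-l)Q$ has constant sign and is nonzero at some integer. Hence $\Phi''(\rho)=\nu_\rho((g-l)Q)\neq0$.
\end{proof}

In the \emph{basic coupling} of two copies $\eta,\xi$ of the process, the jump from $x$ to $x+e$ is made by both copies at rate $Np(e)\min\{g(\eta(x)),g(\xi(x))\}$. It is made by the copy with the larger rate alone at rate $Np(e)|g(\eta(x))-g(\xi(x))|$. This coupling preserves the order $\eta\leq\xi$. If $\xi_s=\eta_s+\delta_x$, then $\xi_t=\eta_t+\delta_{X_t}$ for $t\geq s$. Given the path of $\eta$, the \emph{second class particle} $X$ jumps by $e$ at rate $Np(e)a(\eta_t(X_t))$.

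We also need three classical results. The first is due to Kruzhkov \cite{Kr} and DiPerna \cite{DP}; see \cite{EGH} for this form of the initial condition.

\begin{proposition}\label{mv}
Equation \eqref{cl} has a unique entropy solution $\rho\in C([0,\infty);L^1(\T^d))$, and $\rho_0\mapsto\rho(t)$ is a contraction in $L^1$. Let $\pi_{t,z}$ be a measurable family of probability measures on $I$ such that
\[
\int_0^T\!\!\int_{\T^d}\!\int_I\Big(|r-c|\,\partial_tJ+|\Phi(r)-\Phi(c)|\,m\cdot\nabla J\Big)\pi_{t,z}(dr)\,dz\,dt+\int_{\T^d}|\rho_0-c|\,J(0,z)\,dz\geq0
\]
for all $c>0$ and all nonnegative $J\in C_c^1([0,T)\times\T^d)$. Then $\pi_{t,z}$ is the Dirac mass at $\rho(t,z)$ for almost every $(t,z)$.
\end{proposition}

The second concerns the equation $\dot r=b(t,r)$ on $\R$, in the sense of Filippov \cite{Fi}; see also \cite{BJ1}.

\begin{proposition}\label{fil}
Let $b$ be bounded and measurable, with $\partial_rb\leq\kappa$ in distributions. Then each initial point $(s,r)$ has exactly one forward solution $\Gamma_{s,t}(r)$. The maps $\Gamma_{s,t}$ form a flow, are nondecreasing, and have Lipschitz constant at most $\exp(\kappa(t-s))$. If $b_n\to b$ in $L^1_{\rm loc}$ with the same bounds, then the flows converge locally uniformly.
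\end{proposition}

The third follows from the Lax--Oleinik formula; see \cite[Chapter 11]{Da}.

\begin{proposition}\label{lax}
Suppose that $\Phi''\neq0$ on $I$. Let $v$ be the entropy solution of $\partial_tv+\partial_r\Phi(v)=0$ on $\R$ with $I$-valued data $v_0$, chosen right-continuous in $r$ for $t>0$. It depends continuously on $v_0$ in $L^1_{\rm loc}$, and the following hold.

(a) The map $r\mapsto r-t\Phi'(v(t,r))$ is nondecreasing.

(b) For every $(t,r)$, the segment $s\mapsto r-(t-s)\Phi'(v(t,r))$, $0\leq s\leq t$, is a Filippov solution for the field $\Phi'(v)$.

(c) If $v_0$ is Lipschitz, then ${\rm sgn}(\Phi'')\,\partial_rv\leq\Lip(v_0)$.
\end{proposition}

\section{Linearized dynamics and energy inequality}

For bounded $G$ and $0\leq s\leq t$, let $U_s=P_{t-s}\langle\cdot,G\rangle$. By the basic coupling, its response to one added particle is
\begin{equation}\label{resp}
u_{s,t}(x,\eta):=D_xU_s(\eta)=\E\big[G^N(X_t)\,\big|\,\eta_s=\eta,\ X_s=x\big].
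\end{equation}
In particular $|u_{s,t}|\leq\|G\|_\infty$. To compare different starting points $x$, we construct many second class particles at once, each in the same environment $\eta$.

Let $Z$ be uniform on $[0,1)^d$. Let $(S_k)_{k\in\Z}$ be a two-sided walk with $S_0=\lfloor NZ\rfloor$ and independent increments $S_{k+1}-S_k$ of law $p$. Let $\Pi_k$, $k\in\Z$, be Poisson processes on $[0,\infty)\times[0,\bar a]$ with intensity $N\,d\tau\,dy$. The point $Z$, the increments, the $\Pi_k$ and the process $\eta$ are all independent.

Define a counter $K_{s,t}(k)$, $t\geq s$, as follows. It starts from $K_{s,s}(k)=k$. When it is at $j$, it moves to $j+1$ at the next point $(\tau,y)\in\Pi_j$ with $y<a(\eta_\tau(S_j))$. Its increments are dominated by those of a Poisson process of rate $N\bar a$.

\begin{lemma}\label{flow}
The counters have the following properties.

(i) The map $K_{s,t}$ is nondecreasing, and $K_{0,t}=K_{s,t}\circ K_{0,s}$.

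(ii) Put $Z_j=Z+(S_j-S_0)/N$. Replacing $Z,S_k,\Pi_k$ by $Z_j,S_{j+k},\Pi_{j+k}$ preserves their law, positions being read on the torus. It turns $K_{s,t}(k)$ into $K_{s,t}(j+k)-j$.

(iii) For $k\geq0$, let $V_k=G^N(S_{K_{s,t}(k)})$ and $\mathscr G_k=\sigma(\eta_s,Z,S_0,\dots,S_k)$. Then
\begin{equation}\label{proj}
u_{s,t}(S_k,\eta_s)=\E[V_k\,|\,\mathscr G_k].
\end{equation}

(iv) Let $\eta_\tau\leq\eta'_\tau$ for all $\tau$, and build $K'$ from $\eta'$ with the same $S$ and $\Pi$. Then $K'\leq K$ if $a$ is nonincreasing, and $K'\geq K$ if $a$ is nondecreasing.
\end{lemma}
\begin{proof}
Counters move by unit steps. Almost surely, counters at different indices never move simultaneously, and counters at the same index move together. This gives (i). In (iv), the same argument applies because the points accepted in one environment are also accepted in the other. Statement (ii) holds because the uniform law on the torus is translation invariant.

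For (iii), condition on the path of $\eta$. The process $\tau\mapsto S_{K_{s,\tau}(k)}$ leaves its current site $x$ at rate $Na(\eta_\tau(x))$. It does so by an increment of $S$ that is independent of $\mathscr G_k$ and has not been used before. It is thus a second class particle started at $S_k$, and \eqref{resp} applies.
\end{proof}

For $w:\T_N^d\to\R$, set $\|w\|_1=N^{-d}\sum_x|w(x)|$ and
\[
Aw(x)=N\sum_ep(e)\big(w(x+e)-w(x)\big),\qquad
\mathcal E(w)=N^{1-d}\sum_{x,e}p(e)\big(w(x+e)-w(x)\big)^2.
\]
Since $\sum_xw(x+e)^2=\sum_xw(x)^2$, we have
\begin{equation}\label{dir}
\mathcal E(w)=-2N^{-d}\sum_xw(x)Aw(x)\leq2\|w\|_\infty\|Aw\|_1.
\end{equation}

\begin{lemma}\label{energy}
For all $s\leq t$ and every configuration $\eta$,
\[
\|Au_{s,t}(\cdot,\eta)\|_1\leq R|G|_{BV},\qquad
\mathcal E\big(u_{s,t}(\cdot,\eta)\big)\leq2R\|G\|_\infty|G|_{BV}.
\]
\end{lemma}
\begin{proof}
Start the process from $\eta$ at time $s$, and write $K=K_{s,t}$. By \eqref{proj},
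\[
Au_{s,t}(S_0,\eta)=N\,\E[V_1-V_0\,|\,\mathscr G_0].
\]
Let $\Delta_j=|G^N(S_{j+1})-G^N(S_j)|$. Using Lemma \ref{flow}(i), and then (ii) with shift $-j$, we get
\[
\E|V_1-V_0|\leq\sum_j\E\big[\Delta_j;\,K(0)\leq j<K(1)\big]
=\sum_j\E\big[\Delta_0;\,K(-j)\leq0<K(1-j)\big].
\]
The events in the last sum are disjoint, because $K$ is monotone. The sum is therefore at most
\[
\E\Delta_0\leq\sum_ep(e)\|G(\cdot+e/N)-G\|_{L^1}\leq R|G|_{BV}/N.
\]
This proves the first inequality, and \eqref{dir} gives the second.
\end{proof}

\section{Averaging for the second class particle}

Throughout this section we assume (A1)--(A4). We show that the rapidly varying rate $a(\eta_t(X_t))$ averages to the characteristic speed.

For $z\in\T^d$, let $v^z$ be the solution in Proposition \ref{lax} with data $r\mapsto\rho_0(z+rm)$. Put $\rho(t,z)=v^z(t,0)$, so that $v^z(t,r)=\rho(t,z+rm)$. By Fubini's theorem, $\rho$ is a version of the entropy solution of \eqref{cl}. For $0\leq s\leq t$, define
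\begin{equation}\label{theta}
\theta_{s,t}(z)=\int_0^\infty\mathbf 1\big\{r<(t-s)\Phi'(\rho(t,z+rm))\big\}\,dr
\end{equation}
and
\begin{equation}\label{X}
\gamma^z_{s,t}(r)=r+\theta_{s,t}(z+rm),\qquad\mathcal X_t(z)=z+\theta_{0,t}(z)\,m.
\end{equation}
The curve $t\mapsto\mathcal X_t(z)$ is the forward characteristic from $z$. It is a straight line until it meets a shock, and then follows the shock.

\begin{lemma}\label{char}
(i) If $s>0$, then $\gamma^z_{s,t}$ is nondecreasing and $(t/s)$-Lipschitz.

(ii) For two profiles $\rho_0,\tilde\rho_0$, we have $\|\theta_{s,t}-\tilde\theta_{s,t}\|_{L^1}\leq Ct\|\rho_0-\tilde\rho_0\|_{L^1}$.

(iii) Let $\rho_0$ be Lipschitz. Then $\gamma^z_{s,t}$, $0\leq s\leq t$, is the Filippov flow of $\Phi'(v^z)$, and it is Lipschitz in $r$ uniformly in $z$. The function $\theta_{0,t}(z)$ is continuous in $z$ and uniformly Lipschitz in $t$. If $G,H$ are Lipschitz and $\rho^\lambda$ is the solution with data $\rho_0+\lambda H$, then
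\begin{equation}\label{deriv}
\lim_{\lambda\to0}\frac1\lambda\int_{\T^d}\big(\rho^\lambda(t)-\rho(t)\big)G\,dz=\int_{\T^d}H\,(G\circ\mathcal X_t)\,dz.
\end{equation}
\end{lemma}
\begin{proof}
Take $s<t$ and let $\beta(y)=y-(t-s)\Phi'(v^z(t,y))$. By Proposition \ref{lax}(a), $\beta(y)-(s/t)y$ is nondecreasing. Since $\beta(y)<y$, definition \eqref{theta} reads
\begin{equation}\label{inv}
\gamma^z_{s,t}(r)=\sup\{y:\beta(y)<r\}.
\end{equation}
This proves (i). By Fubini's theorem in \eqref{theta},
\[
\|\theta_{s,t}-\tilde\theta_{s,t}\|_{L^1}\leq(t-s)\|\Phi'(\rho(t))-\Phi'(\tilde\rho(t))\|_{L^1},
\]
so (ii) follows from the $L^1$ contraction.

For (iii), Proposition \ref{lax}(c) allows us to apply Proposition \ref{fil} to $\Phi'(v^z)$, with $\kappa$ independent of $z$. By Proposition \ref{lax}(b) and forward uniqueness, its flow satisfies $\Gamma_{s,t}(\beta(y))=y$ for all $y$. As $\Gamma_{s,t}$ is monotone, \eqref{inv} gives $\Gamma_{s,t}=\gamma^z_{s,t}$. The regularity of $\theta_{0,t}$ follows from the stability of the flow and the boundedness of the field.

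To prove \eqref{deriv}, fix $z$, write $v=v^z$, and let $v^\lambda$ be the perturbed solution on the same line. The bounded function $q=(v^\lambda-v)/\lambda$ is a weak solution of
\[
\partial_tq+\partial_r(b^\lambda q)=0,\qquad b^\lambda=\int_0^1\Phi'\big(v+\sigma(v^\lambda-v)\big)\,d\sigma.
\]
By Proposition \ref{lax}(c), $\partial_rb^\lambda\leq\kappa$ uniformly for small $\lambda$. Let $\Gamma^\lambda$ be the flow of $b^\lambda$, and let $\Gamma^{(n)}$ be the flows of mollifications $b_n$ of $b^\lambda$. For Lipschitz $f$ with compact support, the functions $w_n(s,r)=f(\Gamma^{(n)}_{s,t}(r))$ are uniformly Lipschitz, and
\[
\int q(t)f\,dr-\int q(0)w_n(0)\,dr=\int_0^t\!\!\int q\,(b^\lambda-b_n)\,\partial_rw_n\,dr\,ds\longrightarrow0.
\]
Hence $\int q(t)f\,dr=\int H(z+rm)f(\Gamma^\lambda_{0,t}(r))\,dr$. As $\lambda\to0$ we have $b^\lambda\to\Phi'(v)$ in $L^1_{\rm loc}$, so this converges boundedly to $\int H(z+rm)f(\gamma^z_{0,t}(r))\,dr$. Now take $f(r)=\zeta(r)G(z+rm)$, with $\zeta\in C_c^1(\R)$ and $\int\zeta=1$. Integrating over $z$ and substituting $z'=z+rm$ on both sides gives \eqref{deriv}.
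\end{proof}

We shall often use the law of large numbers for the walk: for each $M$,
\begin{equation}\label{walk}
N^{-1}\max_{|k|\leq MN}|S_k-S_0-km|\longrightarrow0\quad\text{in probability}.
\end{equation}

\begin{lemma}\label{lln}
For $0\leq s<t$,
\begin{equation}\label{lln1}
N^{-1}K_{s,t}(0)-\theta_{s,t}(Z)\longrightarrow0\quad\text{in probability}.
\end{equation}
If $s>0$, or if $\rho_0$ is Lipschitz, then for each $M$,
\begin{equation}\label{lln2}
\max_{|k|\leq MN}\big|N^{-1}K_{s,t}(k)-\gamma^Z_{s,t}(k/N)\big|\longrightarrow0\quad\text{in probability}.
\end{equation}
\end{lemma}
\begin{proof}
We take $a$ nonincreasing. In the other case, every comparison made with Lemma \ref{flow}(iv) is reversed.

\textbf{Step 1:} \eqref{lln1} implies \eqref{lln2}. Fix $r$ and let $k=\lfloor rN\rfloor$. By Lemma \ref{flow}(ii), $N^{-1}K_{s,t}(k)-r-\theta_{s,t}(Z_k)\to0$ in probability. The shift $Z_k-Z$ is independent of $Z$ and tends to $rm$. By continuity of translations in $L^1$, we may therefore replace $\theta_{s,t}(Z_k)$ by $\theta_{s,t}(Z+rm)$. This gives convergence for each $r$. It is locally uniform because $K_{s,t}$ is monotone and $\gamma^z_{s,t}$ is Lipschitz uniformly in $z$.

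\textbf{Step 2:} Lipschitz $\rho_0$ and $s=0$. Fix $z_0\in\T^d$ and $0<\epsilon<1/20$. Choose an open ball $B$ around $z_0$, of radius at most $\epsilon$, such that
\[
|m|\,|\theta_{0,\tau}(z)-\theta_{0,\tau}(z_0)|\leq\epsilon\qquad\text{for }z\in B,\ \tau\leq t.
\]
Let $H\geq0$ be Lipschitz, with $\{H>0\}=B$ and $\int H=1$.

For small $\delta\neq0$, define a law $\mathbb P_\delta$ as follows. Choose $\lambda$ uniformly between $0$ and $\delta$. Choose $S_0=x$ with probability proportional to $H(x/N)$. Then start $\eta$ from the product measure with profile $\rho_0+\lambda H$. Let $\hat{\mathbb P}_\delta$ be the same law, except that the initial marginal $\nu$ at $S_0$ is replaced by the corresponding $\hat\nu$. Put $X_\tau=S_{K_{0,\tau}(0)}$.

Let $\eta^\delta$ be the process with profile $\rho_0+\delta H$. Integrating \eqref{russo} in $\lambda$ and using \eqref{resp}, we obtain
\[
\hat\E_\delta\big[G^N(X_\tau)\big]\sum_xH(x/N)=\frac1\delta\big(\E\langle\eta^\delta_\tau,G\rangle-\E\langle\eta_\tau,G\rangle\big).
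\]
Thus Lemma \ref{hydro} and \eqref{deriv} give, for Lipschitz $G$,
\begin{equation}\label{law}
\lim_{\delta\to0}\lim_{N\to\infty}\hat\E_\delta\big[G^N(X_\tau)\big]=\int H\,(G\circ\mathcal X_\tau)\,dz.
\end{equation}

Call an event \emph{likely} if its probability tends to one when $N\to\infty$ and then $\delta\to0$. The set $\mathcal X_\tau(B)$ lies within distance $2\epsilon$ of $\mathcal X_\tau(z_0)$. By \eqref{law}, it is likely under $\hat{\mathbb P}_\delta$ that $X_\tau/N$ is within $3\epsilon$ of that point on the torus. By \eqref{walk}, it is then likely that
\[
\omega(\tau):=\big(N^{-1}K_{0,\tau}(0)-\theta_{0,\tau}(z_0)\big)m
\]
is within $5\epsilon$ of $\Z^d$.

To rule out winding, take a fixed partition of $[0,t]$ with mesh $h$, where $(\bar a+\max_I\Phi')|m|h<1/4$. By the Poisson bound on the counter, it is likely that all increments of $\omega$ along this partition have norm at most $1/2$. Since $\omega(0)=0$ and $\frac12+5\epsilon<1-5\epsilon$, induction along the partition shows that $|\omega(t)|\leq5\epsilon$ is likely under $\hat{\mathbb P}_\delta$.

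It is also likely under $\mathbb P_\delta$. Indeed, positivity and continuity of \eqref{hat} give, for every event $F$ and every $n$,
\[
\mathbb P_\delta(F)\leq C_n\hat{\mathbb P}_\delta(F)+\sup_{\rho\in I}\sum_{k>n}\nu_\rho(k).
\]

We now return to the unperturbed process, with $S_0$ still weighted by $H$. By the basic coupling and Lemma \ref{flow}(iv), its counter is stochastically larger than the counter under $\mathbb P_\delta$ when $\delta>0$, and smaller when $\delta<0$. Its law does not depend on $\delta$. Therefore
\[
\E\Big[H(S_0/N);\ |m|\,\big|N^{-1}K_{0,t}(0)-\theta_{0,t}(Z)\big|>7\epsilon\Big]\longrightarrow0,
\]
where $Z$ is again uniform. Finitely many of the balls $B$ cover $\T^d$, and the sum of their functions $H$ is bounded below. As $\epsilon$ is arbitrary, \eqref{lln1} follows.

\textbf{Step 3:} Lipschitz $\rho_0$ and $s>0$. The map $\gamma^Z_{0,s}$ is continuous and at bounded distance from the identity. Hence there are bounded random numbers $r_\pm$ with $\gamma^Z_{0,s}(r_\pm)=\pm\epsilon$. Put $k_\pm=\lfloor Nr_\pm\rfloor$. By Steps 1 and 2, $K_{0,s}(k_-)\leq0\leq K_{0,s}(k_+)$ with probability tending to one. On this event, Lemma \ref{flow}(i) gives
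\[
K_{0,t}(k_-)\leq K_{s,t}(0)\leq K_{0,t}(k_+).
\]
After division by $N$, the outer terms converge to $\gamma^Z_{0,t}(r_\pm)=\gamma^Z_{s,t}(\pm\epsilon)$. These are within $t\epsilon/s$ of $\theta_{s,t}(Z)$, which proves \eqref{lln1}.

\textbf{Step 4:} General $\rho_0$. By (A3), there are Lipschitz profiles with $\rho_0^-\leq\rho_0\leq\rho_0^+$ everywhere and $\|\rho_0^+-\rho_0^-\|_{L^1}\leq\epsilon$. The basic coupling with each of them gives $K^+_{s,t}(0)\leq K_{s,t}(0)$ and $K_{s,t}(0)\leq K^-_{s,t}(0)$. By Steps 2 and 3, $N^{-1}K^\pm_{s,t}(0)\to\theta^\pm_{s,t}(Z)$. By Lemma \ref{char}(ii), $\E|\theta^\pm_{s,t}(Z)-\theta_{s,t}(Z)|\leq Ct\epsilon$. Let $\epsilon\to0$.
\end{proof}

\section{A priori bounds and tightness}

A jump from $x$ to $x+e$ changes $U_s(\eta)$ by
\begin{equation}\label{jump}
u_{s,t}(x+e,\eta-\delta_x)-u_{s,t}(x,\eta-\delta_x).
\end{equation}
The configuration here depends on $x$, whereas Lemma \ref{energy} concerns a fixed configuration. The next lemma removes this difference. We call a measure $\mu$ on configurations, with finite point masses, \emph{$\varphi$-regular} if
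\[
g(\eta(x)+1)\,\mu(\eta+\delta_x)\leq\varphi\,\mu(\eta)\qquad\text{for all }x,\eta.
\]
The law of $\eta_0$ is $\varphi$-regular with $\varphi=\max_I\Phi$.

\begin{lemma}\label{reg}
If $\mu$ is $\varphi$-regular, then so is $\mu P_t$ for every $t\geq0$. Moreover, for $f\geq0$,
\begin{equation}\label{palm}
\int g(\eta(x))f(\eta-\delta_x)\,d\mu\leq\varphi\int f\,d\mu.
\end{equation}
\end{lemma}
\begin{proof}
Inequality \eqref{palm} is a change of variable. Let $\varpi(\eta)=\prod_x1/g(\eta(x))!$, so that $g(\eta(x)+1)\varpi(\eta+\delta_x)=\varpi(\eta)$. This identity has two consequences. First, the adjoint $P_t^*$ of $P_t$ with respect to $\varpi$ is the zero-range semigroup with jump law $p(-\cdot)$. Second, $\mu=h\varpi$ is $\varphi$-regular exactly when $h(\eta+\delta_x)\leq\varphi h(\eta)$ for all $x,\eta$. The density of $\mu P_t$ is $P_t^*h$, and the basic coupling for the adjoint process gives
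\[
P_t^*h(\eta+\delta_x)=\E\,h(\eta^*_t+\delta_{X^*_t})\leq\varphi\,\E\,h(\eta^*_t)=\varphi P_t^*h(\eta).
\]
Hence $\mu P_t$ is $\varphi$-regular.
\end{proof}

\begin{lemma}\label{exp}
Let $\mu$ be $\varphi$-regular, and let $f_s=P_{\tau-s}f$ for $0\leq s\leq\tau$. Suppose that $|D_xf_s(\eta)|\leq1$ and $\mathcal E(Df_s(\eta))\leq B$ for all $s,x,\eta$. Then
\[
\mu P_\tau(\exp f)\leq\exp(6\varphi\tau BN^d)\,\mu(\exp f_0).
\]
\end{lemma}
\begin{proof}
The restriction of $\mu$ to $\{|\eta|\leq n\}$ is again $\varphi$-regular. By monotone convergence, we may thus work on a finite state space. With $\mu_s=\mu P_s$, we have
\[
\frac d{ds}\mu_s(\exp f_s)=N\sum_{x,e}p(e)\int g(\eta(x))\exp(f_s(\eta))\,(\exp\Delta-1-\Delta)\,d\mu_s,
\]
where $\Delta=(D_{x+e}f_s-D_xf_s)(\eta-\delta_x)$. As $|\Delta|\leq2$, the last bracket is at most $2\Delta^2$. Also $\exp f_s(\eta)\leq3\exp f_s(\eta-\delta_x)$. By Lemma \ref{reg}, the derivative is at most
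\[
6\varphi N^d\mu_s\big(\mathcal E(Df_s)\exp f_s\big)\leq6\varphi BN^d\mu_s(\exp f_s).
\]
Gronwall's inequality gives the claim.
\end{proof}

\begin{theorem}\label{conc}
Assume (A1)--(A3). There are $c,C>0$ such that, for all $t\geq0$, all bounded $G$ of bounded variation, and all $\lambda$ with $|\lambda|\|G\|_\infty\leq cN^{d/2}$,
\begin{equation}\label{c1}
\E\exp\big(\lambda Y^N_t(G)\big)\leq\exp\Big(C\lambda^2\|G\|_\infty\big(\|G\|_\infty+t|G|_{BV}\big)\Big).
\end{equation}
If $\|G\|_\infty+\Lip(G)\leq1$, $0\leq t'\leq t\leq T$ and $|\lambda|\leq cN^{d/2}$, then
\begin{equation}\label{c2}
\E\exp\big(\lambda(Y^N_t(G)-Y^N_{t'}(G))\big)\leq\exp\big(C_T\lambda^2(t-t')\big).
\end{equation}
\end{theorem}
\begin{proof}
Put $\ell=\lambda N^{-d/2}$ and $f=\ell\langle\cdot,G\rangle$. By Lemma \ref{energy}, Lemma \ref{exp} applies on $[0,t]$ with $B=2R\ell^2\|G\|_\infty|G|_{BV}$. We then apply \eqref{azuma} to $P_tf$, with $\beta=|\ell|\|G\|_\infty$. This gives \eqref{c1}.

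For \eqref{c2}, multiply the law of $\eta_{t'}$ by $\exp(-f)$. The resulting measure is $3\varphi$-regular. Applying Lemma \ref{exp} to it over a time $t-t'$, we find
\[
\E\exp\big(f(\eta_t)-f(\eta_{t'})\big)\leq\exp\big(C\lambda^2(t-t')\big)\,\E\exp\tilde f(\eta_{t'}),\qquad\tilde f=P_{t-t'}f-f.
\]
For $s\leq t'$ we have $DP_{t'-s}\tilde f=\ell(u_{s,t}-u_{s,t'})$. By \eqref{resp} and Lemma \ref{energy},
\[
|u_{s,t}-u_{s,t'}|\leq\min\{2,R\bar a(t-t')\},\qquad\|A(u_{s,t}-u_{s,t'})\|_1\leq2R.
\]
In view of \eqref{dir}, Lemma \ref{exp} applies to $\tilde f$ on $[0,t']$ with $B=C\ell^2(t-t')$. Another use of \eqref{azuma} gives \eqref{c2}.
\end{proof}

In particular, the empirical density $N^{-d}\langle\eta_t,G\rangle$ has standard deviation $O(N^{-d/2})$. The choice $G=1$ shows that this order cannot be improved at any time.

\begin{lemma}\label{tight}
For Lipschitz $G$, the processes $Y^N(G)$ are tight in $D([0,T];\R)$, and their limit points have continuous paths.
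\end{lemma}
\begin{proof}
For $t-t'\geq N^{-d}$, take $\lambda=\pm c(t-t')^{-1/2}$ in \eqref{c2}. This gives $\E|Y_t^N(G)-Y_{t'}^N(G)|^4\leq C(t-t')^2$. By Kolmogorov's criterion, the linear interpolations of $Y^N(G)$ on the grid of mesh $N^{-d}$ are tight in $C([0,T];\R)$.

Let $J$ be the number of jumps in one grid interval. Given $\eta_0$, it is dominated by a Poisson variable of mean $\bar aN^{1-d}|\eta_0|$, so $\E J^4\leq CN^4$. The oscillation of $Y^N(G)$ on that interval is at most $CN^{-1-d/2}(J+\E J)$. Hence the largest oscillation over all grid intervals has fourth moment $O(N^d\cdot N^{-2d})$, which tends to zero.
\end{proof}

\section{Main result}

The effective equation for the fluctuations is the linearization of \eqref{cl}, with no forcing term:
\begin{equation}\label{eff}
\partial_tY+m\cdot\nabla\big(\Phi'(\rho)Y\big)=0,\qquad Y_0=\mathcal W.
\end{equation}
Here $\mathcal W$ is the centered Gaussian field with covariance $\E\,\mathcal W(G)\mathcal W(H)=\int\chi(\rho_0)GH\,dz$. Since $\Phi'(\rho)$ is discontinuous at shocks, we interpret \eqref{eff} as transport by the map $\mathcal X_t$ of \eqref{X}. That is, $Y_t(G)=\mathcal W(G\circ\mathcal X_t)$.

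\begin{theorem}\label{main}
Assume (A1)--(A4), and let $d\geq1$. For every $t\geq0$ and every Lipschitz function $G$ on $\T^d$,
\begin{equation}\label{strong}
\lim_{N\to\infty}\E\big|Y_t^N(G)-Y_0^N(G\circ\mathcal X_t)\big|^2=0.
\end{equation}
Moreover, for every $T>0$ and all Lipschitz $G_1,\dots,G_n$, the process $(Y^N_t(G_i))_{i\leq n}$ converges in law in $D([0,T];\R^n)$. The limit is the continuous centered Gaussian process with covariance
\[
\E\,Y_s(G_i)Y_t(G_j)=\int_{\T^d}\chi(\rho_0(z))\,G_i(\mathcal X_s(z))\,G_j(\mathcal X_t(z))\,dz.
\]
\end{theorem}

\begin{remark}
Let $d=1$, and suppose that a shock has absorbed the characteristics from $[z_-,z_+]$ by time $t$. Then $Y_t$ has a Dirac mass at the shock, with Gaussian weight of variance $\int_{z_-}^{z_+}\chi(\rho_0)\,dz$. Dividing this weight by the jump of the density gives the analogue of the shock displacement found in \cite{FF}.
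\end{remark}

\begin{remark}
The field is centered at its exact mean. For $d\geq2$ one should not expect to center at $\rho$ instead, since already for independent particles the mean differs from $\rho$ by order $1/N$. For $d=1$ we do not prove that the two centerings are equivalent, and we do not identify the limit of the current through a single bond. In these respects \cite{R02,Se} say more about their models. Without (A4) we obtain Theorem \ref{conc} and tightness, but we do not identify the limit.
\end{remark}

The proof rests on two lemmas. The first is the telescoping step, which separates the initial randomness from the randomness produced by the dynamics.

\begin{lemma}\label{tele}
For bounded measurable $G$ and $H$, with $u_{s,t}$ built from $G$,
\[
\E\big|Y_t^N(G)-Y_0^N(H)\big|^2\leq C\,\E\big|G^N(S_{K_{0,t}(0)})-H(Z)\big|^2+C\int_0^t\E\,\mathcal E\big(u_{s,t}(\cdot,\eta_s)\big)\,ds.
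\]
\end{lemma}
\begin{proof}
The process $U_s(\eta_s)$ is the martingale of conditional expectations of $\langle\eta_t,G\rangle$. It is bounded by $\|G\|_\infty|\eta_0|$, and its jumps are given by \eqref{jump}. Therefore
\begin{align*}
&N^d\,\E\big|Y_t^N(G)-Y_0^N(H)\big|^2=\Var\big(U_0(\eta_0)-\langle\eta_0,H\rangle\big)\\
&\qquad+N\int_0^t\sum_{x,e}p(e)\,\E\Big[g(\eta_s(x))\big(u_{s,t}(x+e,\eta_s-\delta_x)-u_{s,t}(x,\eta_s-\delta_x)\big)^2\Big]ds.
\end{align*}
By Lemma \ref{reg}, the second term is at most $\varphi N^d\int_0^t\E\,\mathcal E(u_{s,t}(\cdot,\eta_s))\,ds$. By \eqref{poinc}, the first is at most $CN^d\,\E|u_{0,t}(S_0,\eta_0)-H^N(S_0)|^2$. Finally, \eqref{proj} shows that
\[
u_{0,t}(S_0,\eta_0)-H^N(S_0)=\E\big[G^N(S_{K_{0,t}(0)})-H(Z)\,\big|\,S_0,\eta_0\big],
\]
and Jensen's inequality gives the claim.
\end{proof}

Lemma \ref{energy} shows that the dynamical term is bounded. We now show that it vanishes.

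\begin{lemma}\label{van}
Under (A1)--(A4), for Lipschitz $G$ and $0<s<t$,
\[
\lim_{N\to\infty}\E\,\mathcal E\big(u_{s,t}(\cdot,\eta_s)\big)=0.
\]
\end{lemma}
\begin{proof}
Let $W_k=u_{s,t}(S_k,\eta_s)$. Each $S_k$ is uniform on $\T_N^d$ and independent of $\eta_s$, so
\begin{equation}\label{qv}
\E\,\mathcal E\big(u_{s,t}(\cdot,\eta_s)\big)=\E\sum_{k=0}^{N-1}(W_{k+1}-W_k)^2.
\end{equation}
We compare $W_k$ with the $\mathscr G_0$-measurable sequence $c_k=G(Z+\gamma^Z_{s,t}(k/N)\,m)$. By Lemma \ref{char}(i), $|c_{k+1}-c_k|\leq C_s/N$. By \eqref{lln2} and \eqref{walk}, the bounded variable
\[
\Theta_N=\max_{0\leq k\leq N}|V_k-c_k|
\]
tends to zero in probability, and hence in $L^2$. By \eqref{proj}, $B_k:=W_k-c_k$ satisfies $|B_k|\leq\E[\Theta_N|\mathscr G_k]$. Doob's inequality then gives, for $B^*=\max_{0\leq k\leq N}|B_k|$,
\begin{equation}\label{doob}
\|B^*\|_{L^2}\leq2\|\Theta_N\|_{L^2}\longrightarrow0.
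\end{equation}

Using \eqref{proj} once more, we have $\E[B_k(W_{k+1}-W_k)]=\E[B_k(V_{k+1}-V_k)]$. Consequently,
\begin{align*}
\E\sum_{k=0}^{N-1}(B_{k+1}-B_k)^2&=\E B_N^2-\E B_0^2-2\,\E\sum_{k=0}^{N-1}B_k(B_{k+1}-B_k)\\
&\leq\E(B^*)^2+2\,\E\Big[B^*\Big(C_s+\sum_{k=0}^{N-1}|V_{k+1}-V_k|\Big)\Big].
\end{align*}
Since $K_{s,t}$ is monotone,
\[
\sum_{k=0}^{N-1}|V_{k+1}-V_k|\leq\frac{R\,\Lip(G)}N\big(K_{s,t}(N)-K_{s,t}(0)\big).
\]
This is bounded in $L^2$, by the Poisson bound on the counter. Thus \eqref{doob} yields $\E\sum_k(B_{k+1}-B_k)^2\to0$. As $\sum_k(c_{k+1}-c_k)^2\leq C_s^2/N$, the right-hand side of \eqref{qv} tends to zero.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
There is nothing to prove in \eqref{strong} when $t=0$. For $t>0$, apply Lemma \ref{tele} with $H=G\circ\mathcal X_t$. By \eqref{lln1} and \eqref{walk},
\[
G^N(S_{K_{0,t}(0)})-G\big(Z+\theta_{0,t}(Z)m\big)\longrightarrow0
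\]
in probability. This difference is bounded, so the first term in Lemma \ref{tele} tends to zero. The second term tends to zero by Lemma \ref{van}, Lemma \ref{energy} and dominated convergence. This proves \eqref{strong}.

For bounded measurable $H$, the variable $Y_0^N(H)$ is $N^{-d/2}$ times a sum of $N^d$ independent centered terms with bounded fourth moments. Its variance tends to $\int\chi(\rho_0)H^2dz$, by (A3) and the convergence of cell averages in $L^2$. Lyapunov's theorem gives $Y^N_0(H)\to\mathcal W(H)$ in law. Apply this to linear combinations of the functions $G_i\circ\mathcal X_{t_j}$. Together with \eqref{strong}, it gives convergence of the finite-dimensional distributions. Lemma \ref{tight} provides tightness and continuity of the limit.
\end{proof}

\section{Auxiliary Lemma}

It remains to justify the hydrodynamic limit used in \eqref{law}. For bounded rates it is contained in \cite{R91} and \cite[Chapter 8]{KL}. We include a version of Rezakhlanou's coupling argument in order to cover all rates allowed by (A2).

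\begin{lemma}\label{hydro}
Assume (A1)--(A3), with $\rho_0$ Lipschitz. For every $t\geq0$ and every Lipschitz $G$,
\[
\lim_{N\to\infty}N^{-d}\,\E\langle\eta_t,G\rangle=\int_{\T^d}\rho(t,z)G(z)\,dz.
\]
\end{lemma}
\begin{proof}
For rational $c>0$, run the basic coupling of $\eta$ with the stationary process $\xi$ of density $c$. Couple the initial values monotonically at each site, so that $\E|\eta_0(x)-\xi_0(x)|=|\rho_0(x/N)-c|$. Taking $c$ large shows that all moments of $\eta_t(x)$ are bounded uniformly in $N,t,x$.

Let $\bar L$ be the coupled generator without the factor $N$. Put $\zeta=\eta-\xi$ and $j(x)=|g(\eta(x))-g(\xi(x))|$. Then
\begin{equation}\label{ent}
\bar L|\zeta(x)|=\sum_ep(e)\big(j(x-e)-j(x)\big)-2\sum_ep(e)\,j(x-e)\,\mathbf 1\{\zeta(x-e)\zeta(x)<0\}.
\end{equation}
The last sum is the rate at which discrepancies of opposite signs annihilate at $x$.

Let $Q^N_{t,z}$ be the law of $(\eta_t,\xi_t)$, extended periodically to $\Z^d$ and seen from $\lfloor Nz\rfloor$. Fix $T>t$. Any subsequence has a further subsequence along which, for every rational $c$, the measures $dt\,dz\,Q^N_{t,z}$ on $[0,T]\times\T^d$ converge weakly to a measure $dt\,dz\,Q_{t,z}$. By the moment bounds, local functions of polynomial growth pass to the limit.

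For almost every $(t,z)$, the measure $Q=Q_{t,z}$ is translation invariant. It also satisfies $Q(\bar Lf)=0$ when $f=|\zeta(0)|$, and when $f$ is the indicator of a cylinder, that is, of a set prescribing finitely many coordinates. To see this, test the identity $Q^N_{t,z}(\bar Lf)=N^{-1}\partial_tQ^N_{t,z}(f)$ against smooth functions of $(t,z)$.

We claim that $Q$-almost surely either $\eta\leq\xi$ or $\eta\geq\xi$. By \eqref{ent} and translation invariance, the pairs in which some annihilation has positive rate form a null set. If a cylinder $F$ is null, then $Q(\bar L\mathbf 1_F)=0$ shows that the pairs which can jump into $F$ also form a null set. All these sets are countable unions of cylinders. By induction, almost no pair can reach an annihilation in finitely many jumps.

Now suppose that $\zeta(x)>0>\zeta(y)$. By (A1), $x-y$ is a difference of two sums of elements of the support of $p$. So there are paths of allowed steps from $x$ and from $y$ to a common site. A discrepancy can always make an allowed step: first move the common particles away by joint jumps, and then use $g(k)>0$ for $k\geq1$. Moving the two discrepancies along these paths produces an annihilation. This proves the claim.

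Let $\bar\eta$ and $\bar g$ be the spatial averages of $\eta$ and $g(\eta)$, which exist by the ergodic theorem. The corresponding averages for $\xi$ are $c$ and $\Phi(c)$. By the claim, $(\bar\eta-c)(\bar g-\Phi(c))\geq0$ almost surely. The $\eta$-marginal of $Q$ does not depend on $c$, so this holds for all rational $c>0$ at once. Comparison with constants outside the range of $\rho_0$ gives $\bar\eta\in I$. It follows that $\bar g=\Phi(\bar\eta)$. The claim and the ergodic theorem then give
\[
Q\big(|\zeta(0)|\big)=Q\big(|\bar\eta-c|\big),\qquad Q\big(j(0)\big)=Q\big(|\Phi(\bar\eta)-\Phi(c)|\big).
\]

Drop the last term in \eqref{ent}, test against a nonnegative $J\in C^1_c([0,T)\times\T^d)$, and pass to the limit. The law $\pi_{t,z}$ of $\bar\eta$ under $Q_{t,z}$ then satisfies the inequality in Proposition \ref{mv} for rational $c$, and by continuity for all $c>0$. Hence $Q_{t,z}(\eta(0))=\rho(t,z)$ almost everywhere. This identifies the limit of $N^{-d}\E\langle\eta_t,G\rangle$ weakly in time. These functions of $t$ are Lipschitz uniformly in $N$, by \eqref{gen} and the moment bounds. So the convergence holds at every time.
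\end{proof}

\end{document}
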